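\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\one}{\mathbf{1}}
\newcommand{\convp}{\stackrel{\mathbb{P}}{\longrightarrow}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{The birth of the giant component on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bond percolation on an arbitrary finite transitive graph with $V$
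vertices. Let $p_c$ be the first parameter at which the largest component $\C_1$
accounts for a fixed fraction of the susceptibility, and let $\theta_c$ be the
expected density of $\C_1$ there. We show that at $p=p_c(1+\eps)$,
$$
\E|\C_1|\geq \frac{c\,\eps V}{\log^8(e/\theta_c)}\, .
$$
This needs no triangle condition and no assumption on the geometry. If the graph
is edge-transitive or has bounded degree, $\theta_c\to0$ and
$\eps\geq\theta_c^{1/6}\log^6(e/\theta_c)$, we show further that $|\C_1|$ obeys a
law of large numbers and that the second largest component is negligible. The
results cover tori of every dimension $d\geq2$, and giant components of vanishing
density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec-intro}

Percolation on a large finite transitive graph is expected to pass through a short
critical window, in which several large components compete, and then to enter a
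phase in which one component dominates and grows at least linearly. There are two
obstacles to proving this in general. First, the size of critical components depends
on the graph, and in three dimensions the exponent describing it is not known to
exist. Second, the arguments that join large components near the window draw on
the geometry of the graph, through isoperimetry, planarity or random walk estimates.

Van der Hofstad and Nachmias \cite{HN} established this picture on the hypercube, and
on graphs of growing degree with good random walk behavior. They pointed out that
even under the triangle condition no lower bound on the largest component was
available to rule out a much longer window. Here we treat all transitive graphs.

Let $G$ be a finite, connected, vertex-transitive graph with $V$ vertices and a
marked vertex $0$. Write $\C_j$ for the $j$th largest component of $p$-bond
percolation, $K(0)$ for the component of $0$, and
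$$
N(p)=\E_p|\C_1|\, ,\qquad
\chi(p)=\E_p|K(0)|=\frac1V\,\E_p\sum_{j\geq1}|\C_j|^2\, .
$$
Always $N(p)^2\leq V\chi(p)$, and we locate the transition where the two sides become
comparable. Fix $\lambda\in(0,1)$, let $p_c$ satisfy
\begin{equation}\label{pcdef}
N(p_c)^2\geq\lambda V\chi(p_c)\, ,
\end{equation}
and put
$$
\theta_c=N(p_c)/V\, ,\qquad \ell=\log(e/\theta_c)\, .
$$
Such a $p_c$ exists, since $p=1$ is one. The results hold for every solution of
\eqref{pcdef}, and the least solution is the one to keep in mind.

\begin{theorem}\label{mainthm}
There are $c,C>0$, depending only on $\lambda$, such that on every finite connected
transitive graph
\begin{equation}\label{dominance}
\frac{N(p)^2}{V}\leq\chi(p)\leq C\ell^4\,\frac{N(p)^2}{V}\qquad\text{for all }p\geq p_c\, ,
\end{equation}
and, for $\eps\in(0,1]$ and $p\geq p_c(1+\eps)$,
\begin{equation}\label{growth}
\E_p|\C_1|\geq c\,\ell^{-8}\eps V\, .
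\end{equation}
\end{theorem}

Thus the largest component outgrows its critical size as soon as
$\eps\gg\theta_c\ell^8$. Apart from the logarithms, both this threshold and the bound
\eqref{growth} are attained on the complete graph and on the hypercube.

Uniqueness requires a little more symmetry. Let $\kappa(G)$ be the smallest fraction
of the edges that forms an orbit of the automorphism group. Then $\kappa(G)=1$ if $G$
is edge-transitive, and $\kappa(G)\geq1/m$ if $G$ has degree $m$.

\begin{theorem}\label{uniquethm}
Assume $\kappa(G)\geq\kappa>0$. There is $C=C(\lambda,\kappa)$ such that for
$\eps\in(0,1]$ and $p\geq p_c(1+\eps)$,
\begin{equation}\label{rest}
\E_p\sum_{j\geq2}|\C_j|^2\leq C\,\theta_c^{1/2}\eps^{-1}V^2\, .
\end{equation}
Consequently, along any sequence of such graphs with $\theta_c\to0$, and for any
$p\geq p_c(1+\theta_c^{1/6}\ell^6)$,
$$
\frac{|\C_1|}{N(p)}\convp1\, ,\qquad \frac{|\C_2|}{|\C_1|}\convp0\, ,\qquad
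\E_p|K(0)|=(1+o(1))\frac{N(p)^2}{V}\, .
$$
\end{theorem}

The main new idea is a way to compare components at two different parameters without
knowing anything about their shape. Two independent clusters that intersect can be
spliced, at the moment when one cuts the other off, into a single cluster of a single
configuration. We control how often this happens by a second moment argument along a
depth-first search. The outcome is that, once a large cluster exists, no other family
of clusters can take over the susceptibility at a later time.

\subsection{The Erd\H{o}s and R\'enyi random graph}
In $G(n,p)$ the least solution of \eqref{pcdef} is $(1+O(n^{-1/3}))/n$ and
$\theta_c=\Theta(n^{-1/3})$. Bollob\'as \cite{B} and {\L}uczak \cite{L} showed that
for $n^{-1/3}\ll\eps\ll1$ there is one component of size $(2+o(1))\eps n$ and all
others are much smaller. The constant $2$, the linear growth and the exponent $1/3$
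are not universal. The features one can hope to keep on every graph are growth that
is at least linear, uniqueness and concentration.

\subsection{Random subgraphs of transitive graphs}
Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS1,BCHSS2} showed that under
a triangle condition the largest component has size of order $V^{2/3}$ when $\chi$ is
a small multiple of $V^{1/3}$. Their critical point therefore satisfies \eqref{pcdef}
with $\theta_c=\Theta(V^{-1/3})$. In this case \eqref{growth} matches their upper bound
$O(\eps V)$ up to a factor $\log^8V$. On the hypercube the supercritical asymptotics
are in \cite{HN} and the critical scaling limit is in \cite{BBN}.

In low dimensions, Borgs, Chayes, Kesten and Spencer \cite{BCKS} described the window
under scaling postulates, which they verified for $d=2$. The proof of the conjecture of
Kozma and Nitzan \cite{KN} (see \cite{Gou} for an exposition of the proof found by
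OpenAI) gave continuity of the transition on $\Z^d$. It has been followed by the
polynomial one-arm bound of Feng \cite{Feng} and by the critical scaling relations of
Guo, Li and Zeng \cite{GLZ} for $d=3$.

For general transitive graphs the closest work is that of Easo and Hutchcroft
\cite{EH} and of Easo \cite{E1,E2}, which builds on Alon, Benjamini and Stacey
\cite{ABS}. These papers prove uniqueness, a mean-field lower bound on the density, and
sharpness. They concern giant components of linear size at a fixed distance from the
threshold, with error terms that are logarithmic in $V$. Our theorems start instead
from the critical clusters, however small their density.

\subsection{Sprinkling}
The sprinkling method of \cite{AKS}, and its refinement in \cite{HN}, needs many
edges or short paths between any two large sets of clusters. We count no such paths.
We use only that the sprinkled configuration has forgotten the critical one, which
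follows from the revealment inequality of Schramm and Steif \cite{SS}. On the other
hand, if there were two giant components, then the presence of a critical connection
between them would leave a trace. We detect it with Harris' inequality, adapting an
argument of \cite{EH}.

\subsection{The scope of the theorems}

\noindent{\bf Remark 1.} Theorem \ref{uniquethm} falls short of the expected truth.
We believe that uniqueness holds whenever $\eps\gg\theta_c$, and we do not prove this.
On the hypercube our range is $\eps\geq V^{-1/18+o(1)}$, whereas \cite{HN} reaches
$\eps\gg V^{-1/3}$ and identifies the constant. The gain here is that no information
about the graph is needed.

\medskip\noindent{\bf Remark 2.} The assumption on $\kappa$ cannot be dropped. On
$K_n\times K_2$ (Cartesian product) we have $\theta_c\to0$, but for fixed $\eps$ there
are two giant components with probability bounded away from zero.

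\medskip\noindent{\bf Remark 3.} We do not estimate $\theta_c$. It is of order one on a
cycle. On the torus $\Z_n^d$ with $d\geq2$ fixed, it tends to zero for the least
solution of \eqref{pcdef}. Indeed, any fixed $p>p_c(\Z^d)$ satisfies \eqref{pcdef} for
large $n$, because the giant is then unique and concentrated \cite{EH,E2}. Its density
is asymptotically at most the percolation probability of $\Z^d$, which vanishes as
$p\downarrow p_c(\Z^d)$ by \cite{KN,Gou}.

\subsection{Organization}
Section \ref{sec-overview} states the intermediate results and Section
\ref{sec-prelim} collects known inequalities. Section \ref{sec-search} introduces the
search. It is applied in Section \ref{sec-absorb} to compare two parameters, in Section
\ref{sec-uniform} to bound connection probabilities from below, and in Section
\ref{sec-conc} to prove concentration. The main theorems are proved in Section
\ref{sec-main}, and Section \ref{sec-open} lists open problems.

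\section{Overview of the proof}
\label{sec-overview}

\subsection{Notations and tools}
A configuration $\omega$ assigns independent uniform labels in $[0,1]$ to the edges.
An edge is $p$-open if its label is at most $p$, and $\omega_p$ is the set of such edges.
We write $K_p(x)$ for the $p$-cluster of $x$ and $\tau_p(x,y)=\prob(y\in K_p(x))$, and
drop $p$ when there is only one parameter. A cluster or a connection \emph{off $B$} is
taken in the graph with the vertices of $B$ deleted. The cluster of a deleted vertex is
empty. We use the inequalities of Harris and of van den Berg and Kesten (BK) as stated
in \cite{Grim}.

\subsection{Large components contain large critical clusters}
The main effort goes into the following estimate. It bounds the part of $\chi(q)$ that
comes from $q$-clusters containing no large $p$-cluster.

\begin{theorem}[Absorption]\label{absorb}
Let $G$ be finite and transitive, let $p\leq q$ and let $n\geq2$ be an integer. Let $\B$
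be the event that $K_q(0)$ contains a $p$-cluster of size at least $n$. Then, with an
absolute constant $C$,
$$
\prob(|K_p(0)|\geq n)\;\E\big[|K_q(0)|;\B^c\big]
\leq C\Big(1+\log_+\frac{n}{\chi(p)}\Big)
\Big(\frac{\prob(\B)\,\chi(p)^{3/2}\chi(q)^{3/2}}{n}\Big)^{1/2}.
$$
\end{theorem}

Taking $p=p_c$ and $n$ close to $N(p_c)/2$ gives \eqref{dominance}. A differential
inequality of Aizenman and Barsky then turns \eqref{dominance} into \eqref{growth}.

\subsection{Uniform connection bounds}
With a single parameter, the same method gives an inequality for all graphs. It has the
form of the second moment bound for the occupation time of a Markov chain, and of the
bounds that the switching lemma yields for the Ising model.

\begin{theorem}[Gluing]\label{gluing}
For bond percolation on any finite graph, any vertices $s,w$ and any set of vertices $A$,
$$
\Big(\sum_{x\in A}\tau(s,x)\tau(x,w)\Big)^2
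\leq72\,\tau(s,w)\sum_{x,y\in A}\tau(s,x)\tau(x,y)\tau(y,w)\, .
$$
\end{theorem}

It allows us to show that critical clusters are spread over the whole graph. This
takes the place of the random walk estimates of \cite{HN}.

\begin{theorem}[Uniform lower bound]\label{plateau}
Let $G$ be finite, connected and transitive with $\kappa(G)\geq\kappa$, and assume
\eqref{pcdef}. If $V\geq V_0(\lambda)$, then
$\tau_{p_c}(x,y)\geq c(\lambda,\kappa)\,\chi(p_c)/V$ for all $x,y$.
\end{theorem}

\subsection{Uniqueness implies concentration}
The last ingredient holds at every parameter.

\begin{lemma}[Concentration]\label{conc}
Let $G$ be finite and transitive and put $N=N(p)$. If
$\E_p\sum_{j\geq2}|\C_j|^2\leq\eta N^2$ with $1/N\leq\eta\leq1$, then
$\E_p\big||\C_1|-N\big|\leq C\eta^{1/5}N$ with an absolute constant $C$.
\end{lemma}

\subsection{Sketch of proof of Theorem \ref{absorb}}
Explore $K_q(0)$, and take an independent configuration in which a vertex $x$ lies in
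a large $p$-cluster. If $x\in K_q(0)$, then at some step the exploration cuts $x$ off
from that cluster. Use the first configuration on the explored edges and the second on
the rest. The result is a percolation configuration in which $\B$ occurs. Summing over
$x$ produces a random variable $X$ that vanishes outside $\B$ and whose mean is at
least half the left hand side of the theorem.

The second moment of $X$ involves two vertices $x,y$, with $x$ cut off first. If $y$
was already likely to join $K_q(0)$ when $x$ was cut off, then we are counting
intersections of two independent clusters, and a three-point inequality suffices.
Otherwise $y$ is reached from the $p$-cluster of $x$, and we ask whether $y$ can find
another $p$-cluster of comparable size. Either answer leads to the size of the largest
$p$-cluster inside a typical $q$-cluster, whose mean is at most $\sqrt{\chi(p)\chi(q)}$.

Continuing a depth-first search in two conditionally independent ways is an idea of
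Gladkov \cite{Gla}, who also mentions the use of a random order. The reduction to degree
three is taken from \cite{KN,Feng}, and the branch selected by our search is closely
related to the random path of \cite{Feng}.

\section{Preliminaries}
\label{sec-prelim}

\subsection{The three-point inequality}
Gladkov \cite[Theorem 6.2]{Gla} proved that for bond percolation on any graph,
\begin{equation}\label{gladkov}
\prob(x\lr y\lr z)^2\leq8\,\tau(x,y)\tau(y,z)\tau(z,x)\, .
\end{equation}
This is trivial if two of the vertices coincide. On a transitive graph
$\sum_z\sqrt{\tau(x,z)\tau(z,y)}\leq\chi$, so summing over $z$ gives
$\E[|K(x)|;x\lr y]\leq\sqrt8\,\chi\sqrt{\tau(x,y)}$. By Markov's inequality, and by
summing over $y$,
\begin{equation}\label{bigpair}
\prob(x\lr y,\,|K(x)|\geq n)\leq\sqrt8\,\frac{\chi}{n}\sqrt{\tau(x,y)}\, ,
\qquad \E|K(0)|^2\leq\sqrt8\,\chi\sqrt{V\chi}\, .
\end{equation}

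\subsection{Tightness of the largest component}
Let $n_*$ be the least integer with $\prob(|\C_1|\geq n_*)\leq1/e$. Hutchcroft
\cite[Theorem 2.2]{Hut} proved that on any finite graph, for $\alpha\geq1$,
$$
\prob(|\C_1|\geq\alpha n_*)\leq e^{-\alpha/9}\, ,\qquad
\prob(|\C_1|<n_*/\alpha)\leq27/\alpha\, .
$$
Hence $n_*$ is comparable to $N=\E|\C_1|$, and with absolute constants
\begin{equation}\label{tight}
\E|\C_1|^k\leq C_kN^k\, ,\qquad \Var(\log|\C_1|)\leq C\, .
\end{equation}
Put $Z=\sum_j|\C_j|^2$, so that $\E Z=V\chi\geq N^2$. By the BK inequality the terms
of $Z^2$ coming from distinct clusters have total mean at most $(\E Z)^2$. The others
sum to at most $|\C_1|^2Z$. Thus $\E Z^2\leq(V\chi)^2+CN^2(\E Z^2)^{1/2}$, which gives
\begin{equation}\label{Zmoment}
\E Z^2\leq C(V\chi)^2\, .
\end{equation}
We also note that, by transitivity,
\begin{equation}\label{halftail}
\prob(|K(0)|\geq N/2)\geq V^{-1}\E\big[|\C_1|;|\C_1|\geq N/2\big]\geq N/(2V)\, .
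\end{equation}

\subsection{The magnetization}
Color each vertex green independently with probability $\gamma$, and let $M(p,\gamma)$
be the probability that $K_p(0)$ contains a green vertex. Since
$\gamma\,\partial M/\partial\gamma$ is the probability of exactly one green vertex, the
inequality of Aizenman and Barsky \cite{AB} (see \cite[Section 5]{BCHSS1} for finite
transitive graphs) reads
\begin{equation}\label{ab}
\prob(K_p(0)\text{ contains at least two green vertices})
\leq M^2+pM\frac{\partial M}{\partial p}\, .
\end{equation}

\subsection{Forgetting a lower parameter}
The next lemma is the argument of Schramm and Steif \cite{SS}. We include it because
our algorithm does not determine the function being studied.

\begin{lemma}\label{forget}
Let $G$ be transitive, $0<p<1$, $\eps\in(0,1]$ and $q\geq p(1+\eps)$. Let $Z$ be the
sum of the squared sizes of the $p$-clusters. Then
$$
\Var\big(\E[Z\mid\omega_q]\big)\leq C\eps^{-2}(V\chi(p))^2\sqrt{\chi(p)/V}\, .
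$$
\end{lemma}

\begin{proof}
Let $o$ be an independent uniform vertex and $F=|K_p(o)|$, so that
$f=\E[F\mid\omega_p]=Z/V$. We can find $F$ by querying the edges that touch $K_p(o)$.
Each edge is queried with probability at most $\delta=2\chi(p)/V$. Let $\mathcal G$ be
the information obtained.

Expand $f$ in the orthonormal product basis for $\omega_p$, with coefficients
$\hat f(S)$, and let $g$ be the part with $|S|=k\geq1$. Given $\mathcal G$, the function
$g$ keeps its coefficient on every $k$-set $S$ containing no queried edge. Therefore
$$
\E[g\mid\mathcal G]^2\leq\E[g^2\mid\mathcal G]-\sum_{|S|=k,\ S\text{ unqueried}}\hat f(S)^2\, ,
$$
and the right hand side has mean at most $k\delta\,\E g^2$. Since
$\E g^2=\E[Fg]=\E\big[F\,\E[g\mid\mathcal G]\big]$, we get $\E g^2\leq k\delta\,\E F^2$.

The squared correlation between the states of an edge at $p$ and at $q$ is
$\rho=p(1-q)/(q(1-p))\leq1/(1+\eps)$. Hence
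$$
\Var\big(\E[f\mid\omega_q]\big)=\sum_{S\neq\emptyset}\rho^{|S|}\hat f(S)^2
\leq\delta\,\E F^2\sum_kk\rho^k\leq2\eps^{-2}\delta\,\E F^2\, ,
$$
and \eqref{bigpair} finishes the proof.
\end{proof}

\section{Depth-first search and cut times}
\label{sec-search}
In this section $G$ is any finite graph, $p\leq q$, and $s$ is a vertex.

\subsection{The search}
We first reduce to degree three. Replace each vertex $v$ by a tree of edges that are
always open, and attach the edges of $G$ at $v$ to distinct vertices of this tree. Give
the tree two extra leaves, a \emph{root} and a \emph{counter}, and identify the counter
with $v$. Attach one more leaf, a \emph{flag}, to the neighbor of the counter. The edge
of the flag is open if $v$ is green and closed otherwise. The green set will be either
deterministic or independent as in \eqref{ab}. All this can be done with degrees at most
three. Connections between counters are the same as in $G$. The \emph{size} of a set is
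the number of counters in it.

Let $\K$ be one of two increasing families of sets of vertices: the sets of size at
least $n$, where $n\geq2$, or the sets containing a flag.

Starting from the root of $s$, explore its $p$-cluster by depth-first search. On
discovering a vertex, put its remaining edges, of which there are at most two, in a
uniformly random order. In that order, query whether each edge leading to a still
undiscovered vertex is $p$-open, and follow it at once if it is. When a $p$-cluster is
finished, query the edges from discovered to undiscovered vertices in a fixed order
until a $q$-open one is found, and search the $p$-cluster at its far end. Stop when all
of $K_q(s)$ has been discovered.

Let $z_1,z_2,\ldots$ be the vertices in order of discovery and
$B_t=\{z_1,\ldots,z_{t-1}\}$. Let $\F_t$ be the information available at the moment
$z_t$ is discovered, before its edges are ordered. Sums over $t$ run over the steps of
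the search. Given $\F_t$, the labels are independent, and no edge off $B_t$ has been
queried. Let $S_t$ be the $p$-cluster of $z_t$ off $B_t$. Its vertices are exactly the
ones discovered in an unbroken sequence of steps starting at $t$. Let $T$ be the first
$t$ at which the discovered part of the current $p$-cluster, including $z_t$, belongs
to $\K$, with $T=\infty$ if there is none.

Let $\omega'$ be an independent configuration. Write $\omega^t$ for the configuration
that agrees with $\omega$ off $B_t$ and with $\omega'$ on the edges touching $B_t$.

\begin{lemma}[Splicing]\label{splice}
Let $\EE_t$ be $\F_t$-measurable sets of configurations which, almost surely, are
disjoint subsets of a deterministic set $\EE$. Then for any event $\Phi$ depending on
$\omega$,
$$
\E\sum_t\prob(\Phi\mid\F_t)\one_{\{\omega^t\in\EE_t\}}\leq\prob(\Phi)\prob(\EE)\, .
$$
\end{lemma}

\begin{proof}
Given $\F_t$, the configuration $\omega^t$ has the original product law. Write $e_t$ for
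the measure of $\EE_t$ under that law. It is $\F_t$-measurable, so the left hand side
equals $\E[\one_\Phi\sum_te_t]$, and $\sum_te_t\leq\prob(\EE)$.
\end{proof}

\subsection{Cut times}
Let $D_t$ be the set of counters whose $p$-cluster off $B_t$ is in $\K$, but whose
$p$-cluster off $B_{t+1}$ is not. The sets $D_t$ are disjoint and $D_t\subset S_t$. If
$D_t\neq\emptyset$, then $S_t\in\K$ and $z_t$ is neither a counter nor a flag. For a
counter $x$ put
$$
a_t(x)=\prob(\text{the $p$-cluster of $x$ off $B_t$ is in }\K\mid\F_t)\, ,\qquad
d_t(x)=\prob(x\in D_t\mid\F_t)\, ,
$$
and $a(x)=\prob(K_p(x)\in\K)$. Note that $a_t(x)$ is a function of $B_t$, and
$d_t(x)=a_t(x)-a_{t+1}(x)$. Thus $\sum_td_t(x)\leq a(x)$, with equality if $x$ is
eventually discovered.

Call $t$ \emph{active} if $t<T$ and $D_t\neq\emptyset$. The set $S_t\setminus\{z_t\}$
has at most two $p$-components. Call $t$ \emph{prompt} unless there are two, exactly one
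of them is in $\K$, and that one is searched first. Given $\F_t$ and $\omega$, the time
$t$ is prompt with probability at least $1/2$.

\begin{lemma}\label{chain}
If $t$ is active, then $T<\infty$. If $t<t'$ are both active and $t$ is prompt, then
$D_t$ is the set of counters in one component of $S_t\setminus\{z_t\}$, that component
is fully discovered before time $t'$, and $z_{t'}$ lies in the other component.
\end{lemma}

\begin{proof}
Since $S_t\in\K$, the time $T$ occurs while $S_t$ is being discovered. As $t<t'<T$, we
have $z_{t'}\in S_t$. The component of $S_t\setminus\{z_t\}$ containing $z_{t'}$ contains
$S_{t'}$, so it is in $\K$. Hence $D_t$ consists of the counters of a second component,
which is not in $\K$ and so is searched first.
\end{proof}

\subsection{The first and second moments}
Fix a set $A$ of counters, and define
$$
u_t(x)=\prob(x\in K_q(s)\mid\F_t)\, ,\qquad W_t=\sum_{x\in D_t\cap A}u_t(x)\, ,\qquad
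X=\sum_{t\text{ active and prompt}}W_t\, .
$$
Then $X=0$ on $\{T=\infty\}$. Conditioning on $\F_t$ replaces $\one_{\{x\in D_t\}}$ by
$d_t(x)$, after which $u_t(x)$ may be replaced by the indicator of $x\in K_q(s)$. This gives
\begin{equation}\label{firstmom}
\frac12\sum_{x\in A}\E\Big[\one_{\{x\in K_q(s)\}}\sum_{t<T}d_t(x)\Big]
\leq\E X\leq\sum_{x\in A}\tau_q(s,x)a(x)\, .
\end{equation}
Three lemmas will control the second moment.

\begin{lemma}[Two independent clusters]\label{twocopy}
Put $R=\sum_tW_t\sum_{y\in S_t\cap A}u_t(y)$. Then
$$
\E R\leq Q:=\sum_{x,y\in A}\prob\big(x,y\in K_q(s)\big)\,
\prob\big(y\in K_p(x),\ K_p(x)\in\K\big)\, .
$$
\end{lemma}

\begin{proof}
By Harris' inequality, $u_t(x)u_t(y)\leq\prob(x,y\in K_q(s)\mid\F_t)$. The event
$\{x\in D_t,\ y\in S_t\}$ says that $\omega^t$ lies in a certain $\F_t$-measurable set.
These sets are disjoint, because $x$ is cut off at most once, and all lie in
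$\{y\in K_p(x),\ K_p(x)\in\K\}$. Apply Lemma \ref{splice}.
\end{proof}

For $t<t'$ let $I_{t,t'}=B_{t'+1}\setminus B_t$, and let $\Psi_{t,t'}(y)$ be the event
that $y$ is $q$-connected to $z_t$ off $B_t$.

\begin{lemma}[Old and new connections]\label{oldnew}
If $t<t'$, $z_{t'}\in S_t$ and $y\notin B_{t'+1}$, then
$$
u_{t'}(y)\leq u_t(y)+\prob(\Psi_{t,t'}(y)\mid\F_{t'})\, .
$$
\end{lemma}

\begin{proof}
The set $I=I_{t,t'}$ is connected to $z_t$ off $B_t$. So if $y\in K_q(s)$ and
$\Psi_{t,t'}(y)$ fails, a $q$-open path avoiding $I$ joins $y$ to $B_t$. Every query made
between times $t$ and $t'$ concerns an edge touching $I$. Hence, regarding $I$ as a fixed
set, such a path has the same probability given $\F_{t'}$ as given $\F_t$. Its existence
implies $y\in K_q(s)$.
\end{proof}

Let $H_{t,t'}(x)\in\F_{t'}$ be the event that $z_{t'}\in S_t$, and that $x$ lies in a
component of $S_t\setminus\{z_t\}$ which does not contain $z_{t'}$ and has been fully
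discovered by time $t'$. By Lemma \ref{chain}, it occurs whenever $t<t'$ are active, $t$
is prompt and $x\in D_t$.

\begin{lemma}[Two cuts]\label{twocuts}
Let $\EE_t,\EE$ be as in Lemma \ref{splice} and let $x,y$ be counters. Suppose that
$H_{t,t'}\in\F_{t'}$ and $\Psi_{t,t'}$ are events such that
$H_{t,t'}\cap\Psi_{t,t'}\cap\{y\notin B_{t'+1}\}\subset\{\omega^t\in\EE_t\}$. Then
$$
\E\sum_{t<t'}u_t(x)\,\one_{H_{t,t'}}\,\prob(\Psi_{t,t'}\mid\F_{t'})\,\one_{\{y\in D_{t'}\}}
\leq\tau_q(s,x)\,\prob(\EE)\,a(y)\, .
$$
\end{lemma}

\begin{proof}
Conditioning on $\F_{t'}$, replace the last indicator by $d_{t'}(y)$, which vanishes
unless $y\notin B_{t'+1}$. Then replace $\prob(\Psi_{t,t'}\mid\F_{t'})$ by the indicator
of $\Psi_{t,t'}$. The sum over $t'$ is now at most
$u_t(x)\one_{\{\omega^t\in\EE_t\}}a(y)$, and Lemma \ref{splice} applies.
\end{proof}

\section{Large components contain large critical clusters}
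\label{sec-absorb}
In this section we prove Theorem \ref{absorb}. Take $s=0$, let $A$ be the set of all
counters, and let $\K$ consist of the sets of size at least $n$. Then $\{T<\infty\}=\B$.
Write $\chi_p=\chi(p)$, $\chi_q=\chi(q)$ and
$$
\pi=\prob(|K_p(0)|\geq n)\leq\chi_p/n\, ,
$$
so that $a(x)=\pi$ for all $x$. By \eqref{firstmom},
\begin{equation}\label{firstmom2}
\tfrac12\pi\,\E\big[|K_q(0)|;\B^c\big]\leq\E X\leq\pi\chi_q\, .
\end{equation}

\subsection{Three annealed estimates}
By \eqref{gladkov} and \eqref{bigpair},
$$
Q\leq\frac{8\chi_p}{n}\sum_{x,y}\sqrt{\tau_q(0,x)\tau_q(0,y)}\sqrt{\tau_q(x,y)\tau_p(x,y)}\, .
$$
Bounding the first square root by an arithmetic mean and using Cauchy--Schwarz gives
\begin{equation}\label{Qbound}
Q\leq\frac{8\chi_p}{n}\,\chi_q\sqrt{\chi_p\chi_q}\, .
\end{equation}
Let $Y$ be the size of the largest $p$-cluster contained in $K_q(0)$. Summing over the
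$q$-clusters $K$ and the $p$-clusters $D$,
\begin{equation}\label{Ybound}
\E Y=\frac1V\,\E\sum_K|K|\max_{D\subset K}|D|\leq\sqrt{\chi_p\chi_q}\, ,
\end{equation}
again by Cauchy--Schwarz.

Let $\EE(x,y)$ be the event that $y\in K_q(x)$ and that no $p$-cluster of size at least
$|K_p(x)|/2$ can be reached from $y$ by a $q$-open path avoiding $K_p(x)$.

\begin{lemma}\label{records}
For every $x$ we have $\sum_y\prob(\EE(x,y))\leq2\,\E Y$.
\end{lemma}

\begin{proof}
By transitivity we may fix $y$ and sum over $x$ instead. The set of $x$ for which
$\EE(x,y)$ occurs is a union of $p$-clusters in $K_q(y)$. Of any two of these, one can be
reached from $y$ while avoiding the other, and so has less than half the size of the
other. Their total size is therefore at most twice the largest.
\end{proof}

\subsection{The second moment at one scale}
Each $D_t$ has size less than $2n$. For $b=2^k\chi_p$, $k\geq0$, let $\T_b$ be the set of
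active prompt times $t$ with $|D_t|<2b$ and, if $k\geq1$, with $|D_t|\geq b$. Put
$X_b=\sum_{t\in\T_b}W_t$. Then $X=\sum_bX_b$, and at most $2+(\log_2(n/\chi_p))_+$ values
of $b$ contribute.

\begin{lemma}\label{onescale}
For every $b$ we have $\E X_b^2\leq C\chi_p^{3/2}\chi_q^{3/2}/n$.
\end{lemma}

\begin{proof}
The diagonal terms satisfy $\sum_tW_t^2\leq R$. For $t<t'$ let $i=i(t,t')$ be the size of
$I_{t,t'}$. If $t,t'\in\T_b$, then by Lemma \ref{chain} the set $I_{t,t'}$ contains $D_r$
for every $r\in\T_b$ with $t\leq r<t'$. Call the pair \emph{near} if $i<2b$ and \emph{far}
otherwise.

\medskip\noindent\emph{Near pairs.} If $k\geq1$, a near pair is consecutive in $\T_b$, so
the sum of $W_tW_{t'}$ over near pairs is at most $\sum_tW_t^2\leq R$. If $k=0$, fix $t$.
The sets $D_{t'}$ with $(t,t')$ near have total size less than $4b$, since all but the
last lie in one set $I_{t,t'}$ of size less than $2b$. As $u_{t'}\leq1$, the sum over near
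pairs is at most $4\chi_pX$.

\medskip\noindent\emph{Far pairs.} For $y\notin B_{t'+1}$, let $\Lambda_{t,t'}(y)$ be the
event that in $\omega^t$ the $q$-cluster of $y$ off $I_{t,t'}$ contains a $p$-connected
set of size at least $i/2$. Given $\F_{t'}$, the edges of $\omega^t$ off $I_{t,t'}$ have
their original law. Indeed, each of them either takes its label from $\omega'$ or lies
off $B_{t'+1}$. So $\Lambda_{t,t'}(y)$ has conditional probability at most
$\prob(Y\geq i/2)$. By Lemma \ref{oldnew}, for $y\in D_{t'}$,
\begin{equation}\label{threeterms}
u_{t'}(y)\leq u_t(y)+\prob(Y\geq i/2)
+\prob\big(\Psi_{t,t'}(y)\setminus\Lambda_{t,t'}(y)\mid\F_{t'}\big)\, .
\end{equation}
We multiply by $W_t$, sum over far pairs and over $y\in D_{t'}$, and bound the three terms
in turn.

The sets $D_{t'}$ are disjoint subsets of $S_t$, so the first term contributes at most $R$.

For the second term, fix $t$ and list the counters of the sets $D_{t'}$, with
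$t<t'\in\T_b$, in increasing order of $t'$. If $(t,t')$ is far, a counter of $D_{t'}$ has
position $r\leq i+2b\leq2i$ in this list. Hence the second term contributes at most
$$
X\sum_{r\geq1}\prob(Y\geq r/4)\leq4X\,\E Y\, .
$$

For the third term, expand $W_t$ as a sum over $x\in D_t$. Let $H_{t,t'}\in\F_{t'}$ be the
event that $H_{t,t'}(x)$ occurs, that the component of $x$ in $S_t\setminus\{z_t\}$ has
size less than $2b$, and that $i\geq2b$. It occurs for every far pair with $x\in D_t$.
Suppose that $H_{t,t'}$ and $\Psi_{t,t'}(y)\setminus\Lambda_{t,t'}(y)$ occur, with
$y\notin B_{t'+1}$, and consider $\omega^t$. The $p$-cluster of $x$ contains $I_{t,t'}$, so
it has size at least $i$, and it is $q$-connected to $y$. Since $\Lambda_{t,t'}(y)$ fails,
$\omega^t\in\EE(x,y)$. Moreover,
\begin{equation}\label{drop}
\text{the $p$-cluster of $x$ has size $\geq2b$ off $B_t$ and size $<2b$ off $B_{t+1}$.}
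\end{equation}
Let $\EE_t$ be the set of configurations in $\EE(x,y)$ that satisfy \eqref{drop}. These
sets are disjoint as $t$ varies. By Lemmas \ref{twocuts} and \ref{records}, the expected
contribution of the third term is at most
$$
\pi\sum_{x,y}\tau_q(0,x)\prob(\EE(x,y))\leq2\pi\chi_q\,\E Y\, .
$$

Collecting the bounds and using Lemma \ref{twocopy},
$$
\E X_b^2\leq5Q+8(\chi_p+\E Y)\,\E X+4\pi\chi_q\,\E Y\, .
$$
The lemma follows from \eqref{firstmom2}, \eqref{Qbound}, \eqref{Ybound} and the
inequalities $\pi\leq\chi_p/n$ and $\chi_p\leq\chi_q$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{absorb}.} Since $X_b$ vanishes outside $\B$, we have
$\E X_b\leq(\prob(\B)\,\E X_b^2)^{1/2}$. Sum over $b$, and use Lemma \ref{onescale} and
the lower bound in \eqref{firstmom2}. \qed

\section{Uniform connection bounds}
\label{sec-uniform}

\subsection{Proof of Theorem \ref{gluing}}
Take $p=q$, let $w$ be the only green vertex, and let $\K$ consist of the sets containing
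a flag. Then $a(x)=\tau(x,w)$ and $\{T<\infty\}=\{s\lr w\}$. If $T<\infty$, then $B_T$
contains the only neighbor of the flag of $w$, so $a_T(x)=0$. Thus
$\sum_{t<T}d_t(x)=a(x)$ whenever $x\in K(s)$, and \eqref{firstmom} gives
$$
\E X\geq\frac12\sum_{x\in A}\tau(s,x)\tau(x,w)\, .
$$
Write $\Sigma$ for the double sum in the theorem. By \eqref{gladkov} and the inequality
between geometric and arithmetic means,
$$
Q\leq8\sum_{x,y\in A}\tau(x,y)\sqrt{\tau(s,x)\tau(y,w)\,\tau(s,y)\tau(x,w)}\leq8\Sigma\, .
$$
By Lemmas \ref{chain} and \ref{oldnew},
$$
X^2\leq2R+2\sum_{x,y\in A}\sum_{t<t'}u_t(x)\,\one_{H_{t,t'}(x)}\,
\prob(\Psi_{t,t'}(y)\mid\F_{t'})\,\one_{\{y\in D_{t'}\}}\, .
$$
Suppose that $H_{t,t'}(x)$ and $\Psi_{t,t'}(y)$ occur and $y\notin B_{t'+1}$. Then $x\lr y$
off $B_t$. This fails off $B_{t+1}$, because the component of $x$ there has been discovered
and $y$ has not. In a given configuration this can happen for at most one $t$. So Lemma
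\ref{twocuts} applies with $\EE=\{x\lr y\}$, and $\E X^2\leq2Q+2\Sigma\leq18\Sigma$. We
conclude by $(\E X)^2\leq\tau(s,w)\,\E X^2$. \qed

\subsection{Proof of Theorem \ref{plateau}}
We work at $p=p_c$, write $N=N(p_c)$ and let $m$ be the degree. Put $\bar\tau=\chi/V$ and
$$
U_\alpha(x)=\{y\colon\tau(x,y)\geq\alpha\bar\tau\}\, .
$$
The size of this set does not depend on $x$. We begin with three observations.

\medskip\noindent(i) \emph{There are $\alpha_0,\delta\in(0,1)$, depending only on $\lambda$,
with $|U_{\alpha_0}(x)|\geq\delta V$.} Take $n=\lceil N/2\rceil$. By \eqref{halftail} and
\eqref{pcdef}, $\E[|K(x)|;|K(x)|\geq n]\geq N^2/(4V)\geq\lambda\chi/4$. Summing the first
bound of \eqref{bigpair} over $y$ now gives
$\sum_y\sqrt{\tau(x,y)}\geq cn\geq c'\sqrt{V\chi}$. So $\sqrt{\tau(x,y)/\bar\tau}$, with $y$
uniform, has mean at least $c'$ and second moment $1$. Apply the Paley--Zygmund inequality.

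\medskip\noindent(ii) \emph{If $|U_\alpha(x)\cap U_\alpha(y)|\geq\beta V$, then
$\tau(x,y)\geq\alpha^4\beta^3\bar\tau/2304$.} Remove from the intersection the vertices $z$
for which $\tau(x,z)$ or $\tau(z,y)$ exceeds $4\bar\tau/\beta$. By Markov's inequality, the
remaining set $A$ has $|A|\geq\beta V/2$. Theorem \ref{gluing} gives
$(|A|\alpha^2\bar\tau^2)^2\leq72\,\tau(x,y)(4\bar\tau/\beta)^2|A|\chi$, as required.

\medskip\noindent(iii) \emph{For all $x,y$ we have
$m^{-1}\sum_{x'\sim x}\tau(x',y)\leq4\tau(x,y)$.} First, $pm\geq1/2$. Otherwise
$\chi\leq2$, and the tree-graph bound $\E|K(0)|^2\leq\chi^3$ of \cite{AN} would give
$N^3\leq8V$, which contradicts $N^2\geq\lambda V$ for large $V$. Now let $y\neq x$. Choosing
a uniform open edge at $x$, if there is one, shows that
$$
\tau(x,y)\geq(1-e^{-1/2})\,m^{-1}\sum_{x'\sim x}\prob(x'\lr y\text{ off }\{x\})\, .
$$
Combine this with $\tau(x',y)\leq\prob(x'\lr y\text{ off }\{x\})+\tau(x,y)$.

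\medskip
Put $\eta=\kappa/100$, and define
$$
\alpha_{j+1}=\min\big\{\alpha_j^4(\eta\delta^2)^3/2304,\ \eta\delta\alpha_j/4\big\}\, .
$$
The sizes $|U_{\alpha_j}(x)|$ are nondecreasing and lie between $\delta V$ and $V$. So there
is $j\leq C(\lambda,\kappa)$ such that $U=U_{\alpha_j}$ and $U'=U_{\alpha_{j+1}}$ satisfy
$|U'(x)|\leq(1+\eta)k$, where $k=|U(x)|$. It suffices to show that $U'(x)$ contains every
vertex.

The formula $\rho(x,y)=1-|U(x)\cap U(y)|/k$ defines an invariant pseudometric, and
$\sum_y(1-\rho(x,y))=k$. By (ii), $1-\rho(x,y)\leq\eta\delta$ for $y\notin U'(x)$. In
particular, the $\rho$-ball of radius $1/2$ about $x$ lies in $U'(x)$. Also, the vertices
outside $U'(x)$ contribute at most $\eta k$ to the sum, whence
$\sum_{y\in U'(x)}\rho(x,y)\leq2\eta k$. So every ball of radius $1/10$ has at least
$(1-20\eta)k$ vertices.

No pair can have $1/5<\rho(x,y)\leq2/5$, since $U'(x)$ would then contain two disjoint
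balls of radius $1/10$. Hence $\rho\leq1/5$ is an invariant equivalence relation. The class
$F$ of $x$ lies in $U'(x)$, and $|U'(x)\setminus F|\leq21\eta k$.

Suppose that there is more than one class. As $G$ is connected, some orbit of edges joins
different classes, so every vertex has at least $\kappa m$ neighbors outside its class. At
least $(1-21\eta)k\kappa m$ directed edges therefore go from $U(x)$ to the complement of
$F$. At most $21\eta km$ of them end in $U'(x)\setminus F$. By (iii), a vertex outside
$U'(x)$ has at most $4m\alpha_{j+1}/\alpha_j\leq\eta\delta m$ neighbors in $U(x)$, so at most
$\eta km$ of them end outside $U'(x)$. Thus $(1-21\eta)\kappa\leq22\eta$, which is false.
There is only one class, and the theorem follows. \qed

\section{Concentration of the largest component}
\label{sec-conc}
In this section we prove Lemma \ref{conc}. Color the vertices green with probability
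$\gamma$, put $M=M(p,\gamma)$, and let $\xi_x$ be the indicator that $K(x)$ contains a green
vertex. The proof of the next lemma adapts Gladkov's proof of \eqref{gladkov}.

\begin{lemma}\label{cov}
On a finite transitive graph, $\sum_y\Cov(\xi_x,\xi_y)\leq\sqrt8\,M\sqrt{VM/\gamma}$.
\end{lemma}

\begin{proof}
Run the search with $p=q$ and $s=x$, and let $\K$ consist of the sets containing a flag.
Then $\{\xi_x=1\}=\{T<\infty\}$. If $T=\infty$, then given the completed search, $\xi_y$ has
mean $M-\sum_td_t(y)$. Let $\sigma$ be the time at which the counter $y$ is discovered. Then
$$
\Cov(\xi_x,\xi_y)=\E\Big[\sum_td_t(y);\,T=\infty\Big]
\leq\E\sum_{t<T}\one_{\{y\in D_t\}}\leq2\,\prob(\sigma<T<\infty)\, .
$$
The last step holds because if $t<T$ is prompt and $y\in D_t$, then the component of $y$ in
$S_t\setminus\{z_t\}$ has no flag and is searched first.

Put $h_t=\prob(T<\infty\mid\F_t)$. We claim that $\E[h_\sigma^2;\sigma<T]\leq2M^2$. Condition
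on $\F_\sigma$, with $\sigma<T$. Every open edge from a discovered to an undiscovered vertex
starts at an ancestor of $y$ in the search tree. So $T<\infty$ exactly when some ancestor is
joined to a flag by an open path whose other vertices are undiscovered. In that case let
$z_J$ be the last such ancestor. If $J'$ is a conditionally independent copy of $J$, then
$h_\sigma^2$ is at most twice the conditional probability that both exist and $J'\leq J$.

If $J=t$, then $y\in D_t$. Indeed, $y$ reaches a flag off $B_t$ through $z_t$, and it cannot
do so off $B_{t+1}$ by the choice of $J$. Furthermore, $\prob(J'\leq t\mid\F_\sigma)\leq h_t$,
since this event asks for a path from $B_{t+1}$ to a flag along edges that are unqueried at
time $\sigma$, and hence also at time $t$. By Lemma \ref{splice},
$$
\E[h_\sigma^2;\sigma<T]\leq2\,\E\sum_th_t\one_{\{y\in D_t\}}\leq2M^2\, ,
$$
as claimed. Cauchy--Schwarz now gives $\Cov(\xi_x,\xi_y)\leq\sqrt8\,M\sqrt{\prob(\sigma<T)}$.

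A counter and its flag are examined consecutively. So the number of counters discovered
before $T$ is at most the number of flag edges queried up to and including the first open
one, which has mean $M/\gamma$. Thus $\sum_y\prob(\sigma<T)\leq M/\gamma$, and one more
application of Cauchy--Schwarz proves the lemma.
\end{proof}

\noindent{\bf Proof of Lemma \ref{conc}.} Take $\gamma=\eta^{-4/5}/N\leq1$ and put
$\Xi=\sum_x\xi_x$. Then
$$
\E\big|\Xi-|\C_1|\big|\leq\gamma\,\E\sum_{j\geq2}|\C_j|^2+\E\big[|\C_1|e^{-\gamma|\C_1|}\big]
\leq\gamma\eta N^2+\gamma^{-1}\leq2\eta^{1/5}N\, .
$$
In particular $VM=\E\,\Xi\leq3N$. By Lemma \ref{cov},
$\Var\Xi\leq CN\sqrt{N/\gamma}=C\eta^{2/5}N^2$. The two estimates together prove the
lemma. \qed

\section{Proofs of main theorems}
\label{sec-main}
In this section we write $p=p_c$, $N=N(p_c)$ and $\theta=\theta_c$, and $q$ denotes the
larger parameter. Constants depend on $\lambda$, and in Section \ref{sec-uniqueproof} also
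on $\kappa$. The inequalities \eqref{dominance}--\eqref{rest} are trivial for bounded $V$,
so we assume that $V$ is large. Since $N^2\geq\lambda V$, we may then assume $N\geq4$. We
will use
\begin{equation}\label{chitheta}
\theta^2V\leq\chi(p)\leq\theta^2V/\lambda\, .
\end{equation}

\subsection{Proof of Theorem \ref{mainthm}}
We begin with the upper bound in \eqref{dominance}. Take $n=\lceil N/2\rceil$ and let $\B$
be as in Theorem \ref{absorb}. The number $J$ of $p$-clusters of size at least $n$ is at
most $Z/n^2$, so $\E J^2\leq C$ by \eqref{Zmoment} and \eqref{pcdef}. At most $J$ of the
$q$-clusters contain such a $p$-cluster. By Cauchy--Schwarz and \eqref{tight} at the
parameter $q$,
\begin{equation}\label{nonfree}
V\,\prob(\B)\leq CN(q)\, ,\qquad V\,\E\big[|K_q(0)|;\B\big]\leq CN(q)^2\, .
\end{equation}
If $\E[|K_q(0)|;\B]\geq\chi(q)/2$, the second bound gives \eqref{dominance}. Otherwise we
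apply Theorem \ref{absorb}. By \eqref{halftail} and \eqref{chitheta},
$$
\prob(|K_p(0)|\geq n)\geq\theta/2\, ,\qquad n/\chi(p)\leq1/\theta\, ,\qquad
\chi(p)^{3/2}/n\leq C\theta^2V^{1/2}\, .
$$
We obtain $\chi(q)\leq C\ell\big(\prob(\B)V^{1/2}\chi(q)^{3/2}\big)^{1/2}$, that is,
$V\chi(q)\leq C\ell^4(V\prob(\B))^2$. The first bound in \eqref{nonfree} completes the proof
of \eqref{dominance}.

We turn to \eqref{growth}. Write $L=C\ell^4\geq1$ for the factor in \eqref{dominance}. The
function $N(\cdot)$ is continuous and increasing. Suppose that $p\leq r_0<r_1$ and
$N(r_1)=2N(r_0)$, and put $\vartheta=N(r_0)/V$ and $\gamma=1/N(r_0)$. For $r\in[r_0,r_1]$,
$$
M(r,\gamma)\leq\gamma\chi(r)\leq4L\vartheta\, .
$$
By \eqref{halftail}, with probability at least $\vartheta/2$ the cluster $K_r(0)$ has at
least $N(r_0)/2\geq2$ vertices. So it contains two green vertices with probability at least
$c_0\vartheta$, where $c_0\in(0,1)$ is absolute. Put $c_1=c_0/32$. If
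$\vartheta\leq c_1/L^2$, then $M^2\leq c_0\vartheta/2$, and \eqref{ab} yields
$r\,\partial(M^2)/\partial r\geq c_0\vartheta$. Integrating,
\begin{equation}\label{doubling}
\log(r_1/r_0)\leq16L^2\vartheta/c_0\, .
\end{equation}
If $N(q)/V>c_1/L^2$, then \eqref{growth} holds. Otherwise apply \eqref{doubling} to the
successive doubling times of $N(\cdot)$, starting from $p$, until $q$ is passed. The values
of $\vartheta$ sum to at most $2N(q)/V$. Hence
$\log(1+\eps)\leq\log(q/p)\leq CL^2N(q)/V$, which is \eqref{growth}. \qed

\subsection{Proof of Theorem \ref{uniquethm}}
\label{sec-uniqueproof}
Let $\C_j$ denote the components at the parameter $q$, and put $g=\log|\C_1|$. Let
$Z=\sum_{x,y}\one_{\{y\in K_p(x)\}}$, as in Lemma \ref{forget}. We bound $\Cov(Z,g)$ from
both sides. For vertices $x,y$ define
$$
g_{xy}=\log\max\big\{|\C_1|,\ |K_q(x)\cup K_q(y)|\big\}\geq g\, .
$$
This is an increasing function of $\omega_q$, and it equals $g$ when $y\in K_p(x)$. By
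Harris' inequality,
$$
\E\big[\one_{\{y\in K_p(x)\}}\,g\big]=\E\big[\one_{\{y\in K_p(x)\}}\,g_{xy}\big]
\geq\tau_p(x,y)\,\E g_{xy}\, .
$$
If $x\in\C_1$ and $y\notin\C_1$, then $g_{xy}-g\geq(\log2)|K_q(y)|/|\C_1|$. Summing over
$x,y$ and using Theorem \ref{plateau},
$$
\Cov(Z,g)\geq\sum_{x,y}\tau_p(x,y)\,\E[g_{xy}-g]
\geq c\,\frac{\chi(p)}{V}\,\E\sum_{j\geq2}|\C_j|^2\, .
$$
On the other hand, $g$ is a function of $\omega_q$. By Lemma \ref{forget} and \eqref{tight},
$$
\Cov(Z,g)=\Cov\big(\E[Z\mid\omega_q],g\big)\leq C\eps^{-1}V\chi(p)\,(\chi(p)/V)^{1/4}\, .
$$
Comparing the two bounds and using \eqref{chitheta} proves \eqref{rest}.

Together with \eqref{growth}, this gives
$$
\E\sum_{j\geq2}|\C_j|^2\leq\eta N(q)^2\, ,\qquad \eta=C\theta^{1/2}\ell^{16}\eps^{-3}\, .
$$
We may take $C\geq1/\lambda$, so that $\eta\geq\theta/\lambda\geq1/N\geq1/N(q)$. If
$\theta\to0$ and $\eps=\theta^{1/6}\ell^6$, then eventually $\eps\leq1$, and
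$\eta=C\ell^{-2}\to0$. Lemma \ref{conc} shows that $|\C_1|/N(q)\to1$ in probability, and
Markov's inequality shows that $|\C_2|/N(q)\to0$ in probability. Finally,
$(|\C_1|/N(q))^2$ is uniformly integrable by \eqref{tight}, so
$V\chi(q)=\E\sum_j|\C_j|^2=(1+o(1))N(q)^2$. \qed

\section{Open problems}
\label{sec-open}
\begin{enumerate}
\item Prove the conclusions of Theorem \ref{uniquethm} for all $\eps\gg\theta_c$. The largest
loss in our proof is that Harris' inequality uses only two vertices of a critical cluster.

\item Remove the logarithms from Theorem \ref{mainthm}. They all come from the sum over
scales in Section \ref{sec-absorb}.

\item In low dimensions the window should be much narrower than $\theta_c$. Is the giant
unique on every edge-transitive graph as soon as $\chi(p)/\chi(p_c)\to\infty$? This would
describe the window without reference to any exponent.

\item Find the analogous results for site percolation. The reduction to degree three and the
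inequality \eqref{gladkov} are specific to bonds.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and D. J. Barsky, Sharpness of the phase transition in percolation
models, \emph{Comm. Math. Phys.} 108 (1987), 489--526.

\bibitem{AN} M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in
percolation models, \emph{J. Statist. Phys.} 36 (1984), 107--143.

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, Largest random component of a
$k$-cube, \emph{Combinatorica} 2 (1982), 1--7.

\bibitem{ABS} N. Alon, I. Benjamini and A. Stacey, Percolation on finite graphs and
isoperimetric inequalities, \emph{Ann. Probab.} 32 (2004), 1727--1745.

\bibitem{BBN} A. Blanc-Renaudie, N. Broutin and A. Nachmias, The scaling limit of critical
hypercube percolation, preprint (2024).

\bibitem{B} B. Bollob\'as, The evolution of random graphs, \emph{Trans. Amer. Math. Soc.} 286
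(1984), 257--274.

\bibitem{BCHSS1} C. Borgs, J. T. Chayes, R. van der Hofstad, G. Slade and J. Spencer, Random
subgraphs of finite graphs I. The scaling window under the triangle condition,
\emph{Random Structures Algorithms} 27 (2005), 137--184.

\bibitem{BCHSS2} C. Borgs, J. T. Chayes, R. van der Hofstad, G. Slade and J. Spencer, Random
subgraphs of finite graphs II. The lace expansion and the triangle condition,
\emph{Ann. Probab.} 33 (2005), 1886--1944.

\bibitem{BCKS} C. Borgs, J. T. Chayes, H. Kesten and J. Spencer, The birth of the infinite
cluster: finite-size scaling in percolation, \emph{Comm. Math. Phys.} 224 (2001), 153--204.

\bibitem{E1} P. Easo, Existence of a percolation threshold on finite transitive graphs,
arXiv:2208.09501.

\bibitem{E2} P. Easo, Sharpness and locality for percolation on finite transitive graphs,
arXiv:2408.12039.

\bibitem{EH} P. Easo and T. Hutchcroft, Supercritical percolation on finite transitive graphs
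I: Uniqueness of the giant component, arXiv:2112.12778.

\bibitem{Feng} Y. Feng, Polynomial decay of the one-arm probability for critical percolation
in dimensions three and higher, arXiv:2612.24674.

\bibitem{Gla} N. Gladkov, Percolation inequalities and decision trees, arXiv:2408.08457.

\bibitem{Gou} J.-B. Gou\'er\'e, On the proof of the Kozma--Nitzan conjecture,
arXiv:2610.30063.

\bibitem{Grim} G. Grimmett, \emph{Percolation}, second edition, Springer, 1999.

\bibitem{GLZ} H. Guo, X. Li and Y. Zeng, Quasi-multiplicativity and scaling relations in
three-dimensional critical percolation, arXiv:2612.50439.

\bibitem{HN} R. van der Hofstad and A. Nachmias, Hypercube percolation,
\emph{J. Eur. Math. Soc.} 19 (2017), 725--814.

\bibitem{Hut} T. Hutchcroft, Power-law bounds for critical long-range percolation below the
upper-critical dimension, arXiv:2008.11197.

\bibitem{KN} G. Kozma and S. Nitzan, A reduction of the $\theta(p_c)=0$ problem to a
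conjectured inequality, preprint (2024).

\bibitem{L} T. {\L}uczak, Component behavior near the critical point of the random graph
process, \emph{Random Structures Algorithms} 1 (1990), 287--310.

\bibitem{SS} O. Schramm and J. E. Steif, Quantitative noise sensitivity and exceptional times
for percolation, \emph{Ann. of Math.} 171 (2010), 619--672.

\end{thebibliography}

\end{document}
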